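# A deterministic polynomial-time approximation scheme for #DNF

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that approximates the number of satisfying assignments of an arbitrary DNF formula of size $N$ within a factor $1\pm\varepsilon$, for $\varepsilon=1/\mathrm{polylog}\,N$. The previous bounds, even for constant $\varepsilon$, were $N^{\tilde O(\log N)}$ for relative error and $N^{\tilde O(\log\log N)}$ for additive error. We also give a deterministic polynomial-time algorithm that finds a satisfying assignment of any CNF formula satisfied by a $1/\mathrm{polylog}\,N$ fraction of all assignments.

## 1. Introduction

Arenas, Muñoz and Riveros [AMR20], following Saluja, Subrahmanyam and Thakur [SST95], use logic to identify counting problems that can be approximated efficiently. Their approximation schemes work by reduction to #DNF, followed by the randomized algorithm of Karp and Luby [KL83].

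Whether this randomness is needed is one of the oldest questions in derandomization [AW85, LV96, GMR13, Gol]. It has remained open even for a fixed additive error. We show that randomness is not needed for any fixed, or inverse polylogarithmic, relative error.

For a formula $F$ with $n$ variables and $m$ terms or clauses, let $N=m+n$. Let $\mu(F)$ be the fraction of assignments that satisfy $F$.

**Theorem 1 (counting).** For every integer $A\ge1$ there is a deterministic algorithm that, given a DNF $F$ and $\varepsilon\in(0,1)$, outputs a number between $(1-\varepsilon)\mu(F)$ and $(1+\varepsilon)\mu(F)$ in time
$$N^{O(1)}+2^{O(\varepsilon^{-1/A})}.$$
The implied constants depend only on $A$.

**Theorem 2 (search).** For every integer $A\ge1$ there is a deterministic algorithm that, given $\varepsilon$ and a CNF $F$ with $\mu(F)\ge\varepsilon$, finds a satisfying assignment within a time bound of the same form.

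Both algorithms run in polynomial time for $\varepsilon\ge(\log N)^{-A}$. Theorem 1 assumes nothing about the width of $F$ or the size of $\mu(F)$. Section 9 gives consequences for the logics of [AMR20, SST95] and for probabilistic databases.

### Previous results

The table lists the best bounds known to us when $\varepsilon$ is constant or $1/\mathrm{polylog}\,N$.

| Problem | Previous deterministic time | This paper |
|---|---|---|
| #DNF, relative error $\varepsilon$ | $N^{\tilde O(\log N)}$ [DETT10, GMR13] | $N^{O(1)}$ |
| #DNF or #CNF, additive error $\varepsilon$ | $N^{\tilde O(\log\log N)}$ [GMR13] | $N^{O(1)}$ |
| Satisfying a CNF of density $\varepsilon$ | $N^{\tilde O((\log\log N)^2)}$ [ST17] | $N^{O(1)}$ |

The first bound uses the standard reduction from relative error $\varepsilon$ to additive error $\varepsilon/m$ [LV96]. The second improved Luby and Veličković's bound $N^{\exp(O(\sqrt{\log\log N}))}$ for constant $\varepsilon$. Servedio and Tan call the third problem "perhaps the most basic full derandomization problem that remains open". Polynomial time was known for formulas of constant width [AW85, LV96, Tre04].

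Our scheme is not *fully* polynomial: the case $\varepsilon=1/N$ remains open. The constant exponents are very large.

### Ideas and credit

Let $L\approx\log N$. Luby and Veličković reduce additive approximation to fooling DNFs of width $k=\Theta(\log L)$. They use an independent generator on each of $O(L/\log L)$ blocks of variables. This takes polynomial time if the generator has only $L^{O(1)}$ outputs. We add three ingredients.

1. **A generator of that size (Sections 3–4).** Lovett, Wu and Zhang [LWZ20] showed that narrow DNFs have small *lower* approximators. We show that a suitable lower approximator also *determines* an upper approximator. The upper approximator may have many terms, but there are so few pairs that we can list them all and fool them directly.

2. **Relative error for terms of any width (Sections 6–7).** We alternate exact branching on popular literals with pseudorandom assignments to blocks. A potential function shows that $O(L/\log L)$ blocks suffice. This avoids the reduction to additive error $\varepsilon/m$.

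3. **A polynomial-time reduction from search to counting (Section 8).** We follow the block-by-block framework of [AW85, ST17]. The switching argument uses Kelley's idea of decoding from a full assignment [Kel21].

The proofs of Theorems 1 and 2 are self-contained.

## 2. Preliminaries

Logarithms are to base 2. A *term* $T$ is a consistent, possibly empty, set of literals, and its *width* is $|T|$. A DNF $F$ is a list of terms, with repetitions allowed, and $|F|$ is the length of the list. We write $\mathrm{var}(\cdot)$ for the set of variables that occur in a term or formula. For a set $B$ of variables, $T_B$ is the set of literals of $T$ on variables in $B$.

Assigning variables deletes the falsified terms and removes the satisfied literals from the other terms. We make no other simplification. A random element of a list is always uniform.

**Parameters.** Fix $A$. Implied constants depend only on $A$. Let $L$ be the least integer that is at least $\log N$, at least $\varepsilon^{-1/A}$, and at least a sufficiently large constant $L_0(A)$. All formulas given to our algorithms then have at most $2^L$ terms and at most $2^L$ variables. From now on we put
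$$\varepsilon=L^{-A},\qquad \gamma=\varepsilon/L,$$
and aim for time $2^{O(L)}$. For Theorem 1, relative error $O(\varepsilon)$ is enough, since we can then use $A+1$ in place of $A$.

**Deletion principle.** If a random subformula $F'$ omits each term of $F$ with probability at most $\theta$, then
$$(1-\theta)\mu(F)\le \mathbb E\,\mu(F')\le\mu(F).\tag{1}$$
This holds because an assignment satisfying $F$ still satisfies $F'$ whenever its first satisfied term is kept.

We use the following standard form of the method of conditional expectations.

**Lemma 3.** Consider a product distribution on $\Sigma^n$ and functions $f_1,\dots,f_M:\Sigma^n\to[0,1]$, called *tests*. Suppose the conditional expectation of each test, given any initial segment of coordinates, is rational and computable in time $\tau$. Given $\delta\in(0,1)$, one can compute a list of $O(\delta^{-2}\log 2M)$ points on which the average of each $f_i$ is within $\delta$ of $\mathbb Ef_i$. The time is $\mathrm{poly}(M,n,|\Sigma|,\tau,1/\delta)$.

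*Proof.* Let $\lambda=\delta/2$, and let $g$ range over the $2M$ functions $\pm(f_i-\mathbb Ef_i)$. Put
$$W_r=\sum_g\prod_{j\le r}\bigl(1+\lambda g(y_j)\bigr).$$
Given $y_1,\dots,y_r$, the quantity $W_{r+1}$ is an affine function of the values $f_i(y_{r+1})$, and its mean is $W_r$. We can therefore choose $y_{r+1}$ coordinate by coordinate so that $W_{r+1}\le W_r$.

Every product then stays at most $2M$. Since $\ln(1+u)\ge u-u^2$ for $|u|\le1/2$, the average of each $g$ over $y_1,\dots,y_r$ is at most $\lambda+\ln(2M)/(\lambda r)$. This is at most $\delta$ once $r\ge\lambda^{-2}\ln 2M$. ∎

## 3. A small family of sandwiching pairs

Up to constants, the next lemma is from [LWZ20]. We give a short proof that uses Shearer's entropy argument in place of hypercontractivity.

**Lemma 4.** Let $T_1,T_2,\dots$ be a finite list of terms of width at most $k$. Let $p_i$ be the probability that $T_i$ is the first term satisfied by a uniform assignment. Then for $0<\beta\le1$,
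$$\sum_i p_i^{\beta}\le(2/\beta)^k.$$

*Proof.* Let $\Omega_i$ be the set of assignments whose first satisfied term is $T_i$. Choose a set $I$ containing each variable independently with probability $\beta$, and let $\rho$ be a uniform assignment to $I$. Let $q_i$ be the probability that $\rho$ extends to a point of $\Omega_i$.

Suppose $p_i>0$, and let $X$ be uniform on $\Omega_i$. The chain rule gives $H(X_I)\ge\sum_{j\in I}H(X_j\mid X_{<j})$ for each fixed $I$. Hence $\mathbb E_IH(X_I)\ge\beta H(X)$. The projection of $\Omega_i$ to $I$ has at least $2^{H(X_I)}$ points, so by convexity
$$q_i\ge\mathbb E_I\,2^{H(X_I)-|I|}\ge2^{\beta(H(X)-n)}=p_i^\beta.$$

Say that $\rho$ *fixes* a term if it sets all its literals to true. Let $E_i$ be the event that $T_i$ is the first term fixed by $\rho$. Obtain $\rho'$ from $\rho$ by setting all literals of $T_i$ to true, overwriting if necessary. Then $\rho'$ is distributed as $\rho$ conditioned on fixing $T_i$, an event of probability at least $(\beta/2)^k$.

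If $\rho$ extends to $x\in\Omega_i$, then $\rho'$ also extends to $x$, so $\rho'$ fixes no earlier term. Thus $\Pr[E_i]\ge(\beta/2)^kq_i$. The events $E_i$ are disjoint, and the lemma follows. ∎

Fix $k\ge1$ and $\delta\in(0,1)$. For a DNF $G$ of width at most $k$, define its **closure** $G^+$ to be the disjunction of all terms $S$ such that
$$|S|\le k,\qquad \mathrm{var}(S)\subseteq\mathrm{var}(G),\qquad \mu(S\wedge\neg G)\le\delta^2\,16^{-k}.$$

**Lemma 5.** Let $0<\beta\le1$. Every DNF $F$ of width at most $k$ has a subformula $G$ with at most $\delta^{-2\beta}(64/\beta)^k$ terms such that
$$G\le F\le G^+\ \text{ pointwise},\qquad \mu(G^+)\le\mu(G)+\delta.$$

*Proof.* Put $\eta=\delta^2\,32^{-k}$. Start with $G$ empty. While some term $T$ of $F$ has $\mu(T\wedge\neg G)>\eta$, append it to $G$. By Lemma 4, $|G|\eta^\beta\le(2/\beta)^k$, which gives the size bound. Clearly $G\le F$.

Let $T$ be a term of $F$, and let $S=T_{\mathrm{var}(G)}$. The other literals of $T$ are independent of $S\wedge\neg G$, so
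$$\mu(S\wedge\neg G)=2^{|T|-|S|}\mu(T\wedge\neg G)\le2^k\eta=\delta^2\,16^{-k}.$$
Thus $S$ is a term of $G^+$. Since $T$ implies $S$, we get $F\le G^+$.

Finally, list the terms of $G$ followed by those of $G^+$. Each term in the second part has $p_i\le\delta^2\,16^{-k}$, and hence $p_i\le\delta\,4^{-k}\sqrt{p_i}$. By Lemma 4 with exponent $1/2$, these $p_i$ sum to at most $\delta$. Their sum is $\mu(G^+\wedge\neg G)$. ∎

## 4. A generator with $L^{O(1)}$ outputs

**Proposition 6.** There is a constant $c=c(A)\in(0,1)$ with the following property. Let $k=\lfloor c\log L\rfloor$ and $n\le2^L$. In time $2^{O(L)}$ one can compute a list $Y$ of $L^{O(1)}$ strings in $\{0,1\}^n$ such that every DNF $F$ of width at most $k$ satisfies
$$(1-\gamma)\mu(F)\le\Pr_{y\in Y}[F(y)=1]\le(1+\gamma)\mu(F).\tag{2}$$

*Proof.* Put $\delta=\gamma/(3L)\ge L^{-A-3}$ and $\beta=1/(16(A+3))$. Choose a rational $c>0$ with $c\log(64/\beta)\le1/8$. The size bound in Lemma 5 is then at most $L^{1/4}$. Also $2^k\le L$ and $kL^{1/4}\le\sqrt L$.

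*Fooling all pairs on a small universe.* Find a prime $q$ between $L^2/\delta$ and $2L^2/\delta$, and take $q$ Boolean variables indexed by $\mathbb F_q$. As tests, take $G$ and $G^+$ for every DNF $G$ on these variables with width at most $k$ and at most $L^{1/4}$ terms.

There are at most $2(2q+2)^{\sqrt L}\le2^L$ tests. Each depends on at most $\sqrt L$ variables, so its truth table and conditional expectations can be computed in time $2^{O(L)}$. Lemma 3 gives a list $Y_0$ of $O(L/\delta^2)$ strings that fools every test with additive error $\delta$.

*Hashing the variables.* Associate with the $n$ variables distinct polynomials $P_1,\dots,P_n$ over $\mathbb F_q$, of degree less than $L$ and with coefficients in $\{0,1\}$. Let $Y$ list the strings
$$(z_{P_1(a)},\dots,z_{P_n(a)}),\qquad a\in\mathbb F_q,\ z\in Y_0.$$

Given $F$, take $G$ from Lemma 5. The map $i\mapsto P_i(a)$ fails to be injective on $\mathrm{var}(G)$ for at most a fraction $|\mathrm{var}(G)|^2L/q\le\delta$ of the values $a$. For every other $a$, it renames $G$ and $G^+$ into two of our tests. For such $a$, the probability over $z$ that $F$ accepts therefore lies in
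$$[\mu(G)-\delta,\ \mu(G^+)+\delta]\subseteq[\mu(F)-2\delta,\ \mu(F)+2\delta].$$

The total additive error is at most $3\delta\le\gamma2^{-k}$. If $F$ has a term, then $\mu(F)\ge2^{-k}$ and (2) follows. If it has none, all three quantities in (2) are zero. ∎

Fix this $k$ and $Y$. Say that a set $B$ of variables **overloads** a term $T$ if $|T_B|>k/2$.

Put $\kappa=k/C$ for a large integer $C=C(A)$. A binomial random variable $X$ with mean at most $2\kappa$ satisfies $\Pr[X\ge r]\le(2e\kappa/r)^r$. Since $k\ge(c/2)\log L$, we can choose $C$ so that every such $X$ satisfies
$$\Pr[X>k/2]\le(4e/C)^{k/2}\le\gamma/2.\tag{3}$$
Note that $\kappa=\Theta(\log L)$ and $\kappa\le\log L$.

## 5. Formulas of logarithmic width

We now use $Y$ in the colouring argument of [LV96, GMR13], keeping track of relative error.

**Proposition 7.** If $F$ has width at most $100L$, then $\mu(F)$ can be approximated within a factor $1\pm2\varepsilon$ in time $2^{O(L)}$.

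*Proof.* Let $t=\lceil50L/\kappa\rceil\le L$. Colour the variables independently and uniformly with $t$ colours. By (3), a given colour class overloads a given term with probability at most $\gamma/2$.

Apply Lemma 3, with error $\gamma/2$, to the indicators of these events. Their conditional expectations are binomial tails. We obtain a list of colourings under which each term is overloaded by some class with probability at most $t\gamma\le\varepsilon$.

For a colouring $h$ in the list, let $F_h$ be $F$ with all overloaded terms deleted. By (1), the average of $\mu(F_h)$ lies between $(1-\varepsilon)\mu(F)$ and $\mu(F)$.

Choose $y^1,\dots,y^t\in Y$ independently, and give variable $i$ the value $y^{h(i)}_i$. Let $a_h$ be the probability that this assignment satisfies $F_h$.

To compare $a_h$ with $\mu(F_h)$, replace uniform bits by a string from $Y$, one class at a time. Fixing all variables outside one class leaves a DNF of width at most $k$. By (2), each replacement multiplies the acceptance probability by a factor in $[1-\gamma,1+\gamma]$. Hence the average of $a_h$ lies between $(1-\varepsilon)^2\mu(F)$ and $e^\varepsilon\mu(F)$.

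We output this average, computing it by enumeration. The time is $2^{O(L)}$ because
$$|Y|^t=2^{O(\log L)\cdot O(L/\log L)}=2^{O(L)}.\qquad∎$$

This already settles the additive problem, since terms wider than $2L$ have total measure at most $2^{-L}$. For relative error we must also handle formulas in which every term is wide.

## 6. Formulas whose terms are close together

**Proposition 8.** Suppose $|T\setminus S|\le D:=L^{A+3}$ for all terms $T,S$ of $F$. Then $\mu(F)$ can be approximated within a factor $1\pm O(\varepsilon)$ in time $2^{O(L)}$.

We describe a random process with $2^{O(L)}$ possible runs. The algorithm enumerates the runs and returns the expected output.

### 6.1 Blocks

Let $H$ be a DNF whose term widths lie in $[w,w+2L]$, where $w>98L$. Consider a random set $B$ that contains each unassigned variable independently with probability $\kappa/w$. For each term $T$, the mean of $|T_B|$ is at most $2\kappa$.

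Apply Lemma 3 with error $\gamma/2$ to the tests $\mathbf 1[B\text{ overloads }T]$ and $2^{-|(S\setminus T)_B|}$, for all terms $S,T$ of $H$. The latter test has mean $(1-\kappa/(2w))^{|S\setminus T|}$. There are $2^{O(L)}$ tests, and their conditional expectations are binomial tails or products.

In time $2^{O(L)}$ we obtain a list $\mathcal B(H)$ of $L^{O(1)}$ sets. For random $B\in\mathcal B(H)$ and all terms $S,T$,
$$\Pr[B\text{ overloads }T]\le\gamma,\tag{4}$$
$$\mathbb E\,2^{-|(S\setminus T)_B|}\le e^{-\kappa|S\setminus T|/(2w)}+\gamma.\tag{5}$$

### 6.2 The process

The process maintains a DNF $H$, initially $F$. A term keeps its identity as its literals are removed, and it is *present* until it is deleted. Each term has a counter, initially zero.

Put $R=\lceil80L/\kappa\rceil\le L$, and repeat the following steps.

1. **Split.** While some literal occurs in more than half of the terms of $H$, take the first such literal. Increase by one the counter of each present term that does not mention its variable. Then set that variable to a uniform random bit.

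2. **Trim.** If $H$ has no terms, stop and output $0$. Otherwise let $w$ be the least width of a term, and delete all terms wider than $w+2L$. If $w\le98L$, stop and output the estimate of $\mu(H)$ from Proposition 7.

3. **Block step.** Choose $B\in\mathcal B(H)$ at random, and delete the terms it overloads. Choose $y\in Y$ at random, and assign the variables in $B$ according to $y$.

The process **aborts**, with output $0$, in two cases:

- (a) It is about to split a variable or make a block step, and every present term has counter greater than $8L$.
- (b) It is about to make block step number $R+1$.

**Running time.** Consider a node of the tree of runs at which a split or block step is performed. Some term $T$ is present there with counter at most $8L$. The outcome of every earlier split on a variable of $T$ is forced by the presence of $T$. The node is therefore determined by:

- the term $T$;
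- the number of earlier splits and block steps, which is at most $n+R$;
- at most $8L$ bits for the other splits;
- at most $R$ choices of a pair $(B,y)$, each from $L^{O(1)}$ options.

Since $R=O(L/\log L)$, there are $2^{O(L)}$ such nodes. Each has $L^{O(1)}$ children, and every node takes time $2^{O(L)}$ to process.

**Preservation of measure.** Let $H_{\rm end}$ be the formula at the moment the process stops or aborts. The three steps affect $\mu(H)$ as follows.

- A split preserves $\mu(H)$ in expectation.
- A trim loses at most $2^L\cdot2^{-w-2L}\le2^{-L}\mu(H)$.
- A block step multiplies $\mu(H)$, in expectation, by a factor between $(1-\gamma)^2$ and $1+\gamma$. For the deletion, use (1) and (4). For the assignment, apply (2) after fixing the variables outside $B$.

A run has at most $R$ block steps and $R+1$ trims. Therefore
$$\mathbb E\,\mu(H_{\rm end})=(1\pm O(\varepsilon))\,\mu(F).$$
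On runs that do not abort, the output is within a factor $1\pm2\varepsilon$ of $\mu(H_{\rm end})$. So Proposition 8 follows once we prove
$$\mathbb E\bigl[\mu(H_{\rm end})\,\mathbf 1_{\rm abort}\bigr]\le\varepsilon\mu(F).\tag{6}$$

### 6.3 Following one term

Fix a term $T$ of $F$. Define a modified process, with law $\mathbb P_T$, in which each random *assignment* is conditioned on not falsifying $T$. The block $B$ is still uniform in $\mathcal B(H)$. The modified run ends at once if $T$ is trimmed or overloaded. By (2), the conditioning events have positive probability.

Let $\pi$ be a run at whose end $T$ is present, and let $T^\pi$ be what remains of $T$. We claim that
$$\Pr[\pi]\,\mu(T^\pi)\le(1+\gamma)^R\,\mu(T)\,\mathbb P_T[\pi].\tag{7}$$
To see this, compare the two sides step by step.

- A split on a variable outside $T$ has the same probabilities in both processes and leaves the measure of $T$ unchanged.
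- A split on a variable of $T$ has probability $1/2$ in the original process and $1$ in the modified one. It doubles the measure of $T$.
- A block step with $|T_B|=j$ multiplies the measure of $T$ by $2^j$. By (2), the event on which we condition has probability at most $(1+\gamma)2^{-j}$.

This proves (7). We will show that
$$\mathbb P_T[\text{abort with }T\text{ present}]\le2\cdot2^{-2L}.\tag{8}$$
Given (8), bound $\mu(H_{\rm end})$ by the sum of the measures of its terms. By (7) and $\mu(T)\le\mu(F)$, the left side of (6) is at most
$$2^L\cdot e^\varepsilon\mu(F)\cdot2^{1-2L}\le\varepsilon\mu(F).$$

It remains to prove (8). In the rest of this section, probabilities and expectations refer to $\mathbb P_T$.

**Aborts of type (a).** Suppose a split increases the counter of $T$. With probability $1/2$ the popular literal is set to false, which deletes more than half of the terms. So the expected value of $|H|$ is multiplied by at most $3/4$. No step increases $|H|$. Hence
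$$(4/3)^{\mathrm{counter}(T)}\,|H|\,\mathbf 1[T\text{ is present}]$$
is a supermartingale, with initial value at most $2^L$. The probability of ending with $T$ present and its counter above $8L$ is at most $2^L(3/4)^{8L}\le2^{-2L}$.

**Aborts of type (b).** A *checkpoint* is a moment at which the trim step finishes without stopping. Define
$$\Phi_r=|H|\cdot|T|^{\kappa},$$
using the current $H$ and $T$ at checkpoint $r$. Put $\Phi_r=0$ if that checkpoint is not reached with $T$ present.

When the split step finishes, each literal of $T$ is missing from at least half of the terms. So the current terms at that moment satisfy
$$\frac1{|H|}\sum_{S\in H}|T\setminus S|\ge\frac{|T|}2.\tag{9}$$
Assigning variables never increases $|T\setminus S|$ for two terms that remain present. Hence (9) gives $|T|\le2D$ at the first checkpoint, and
$$\Phi_1\le2^L(2D)^\kappa=2^{L+O(\log^2L)}\le2^{2L}.$$

**Claim.** Conditioned on the run up to checkpoint $r$, we have $\mathbb E\,\Phi_{r+1}\le2^{-\kappa/20}\,\Phi_r$.

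*Proof.* We may assume that $T$ is present and that the block step is performed. Let $H,T,w$ denote their values at the checkpoint. All term widths lie in $[w,w+2L]$, and $w>98L$.

Call a term $S$ of $H$ *far* if $|T\setminus S|\ge w/8$. A far term satisfies
$$|S\setminus T|=|T\setminus S|+|S|-|T|\ge w/8-2L\ge w/10.$$
Let $Z$ be the number of far terms that survive the block step, with $Z=0$ if $T$ is overloaded.

Fix a block $B$ that overloads neither $S$ nor $T$. Then $S_B\cup T_B$ is either inconsistent or a term of width $|T_B|+|(S\setminus T)_B|\le k$. By (2),
$$\Pr_{y\in Y}[\,y\text{ satisfies }S_B\mid y\text{ satisfies }T_B\,]\le\frac{1+\gamma}{1-\gamma}\,2^{-|(S\setminus T)_B|}.$$
Average over $B$ using (5), and note that $\gamma\le e^{-\kappa/20}$. This gives
$$\mathbb EZ\le2|H|\,(e^{-\kappa/20}+\gamma)\le4e^{-\kappa/20}|H|.$$

Suppose checkpoint $r+1$ is reached with $T$ present. Let $H'$ and $T'$ be the formula and the term just before the trim that leads to it. Then $\Phi_{r+1}\le|H'|\,|T'|^\kappa$. There are two cases.

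- If $|T'|\le|T|/2$, then $\Phi_{r+1}\le2^{-\kappa}\Phi_r$.
- Otherwise $|T'|>w/2$. The numbers $|T'\setminus S'|$, for $S'\in H'$, are at most $|T'|$, and by (9) their mean is at least $|T'|/2$. So at least a third of them are at least $|T'|/4>w/8$. The corresponding terms were far and survived the block step. Thus $|H'|\le3Z$.

In all cases $\Phi_{r+1}\le2^{-\kappa}\Phi_r+3Z|T|^\kappa$. Therefore
$$\mathbb E\,\Phi_{r+1}\le\bigl(2^{-\kappa}+12e^{-\kappa/20}\bigr)\Phi_r\le2^{-\kappa/20}\,\Phi_r,$$
where the last inequality holds because $L$, and hence $\kappa$, is large. ∎

By the claim, $\mathbb E\,\Phi_{R+1}\le2^{2L-\kappa R/20}\le2^{-2L}$. An abort of type (b) with $T$ present forces $\Phi_{R+1}\ge1$, so it has probability at most $2^{-2L}$. This proves (8), and with it Proposition 8. ∎

## 7. Proof of Theorem 1

We use ball growing, as in [Awe85], to divide an arbitrary DNF $F$ into almost disjoint pieces of small diameter. The distance between two terms is $|T\triangle S|$, the size of the symmetric difference of their sets of literals.

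Put $J=2L/\varepsilon$. While terms remain, do the following.

1. Choose a remaining term $T_0$ of least width. For $0\le i\le J$, let $F_i$ consist of the remaining terms within distance $6Li$ of $T_0$.
2. Compute an estimate $e_i$ of each $\mu(F_i)$ by Proposition 8. It applies because $F_i$ has diameter at most $12LJ=24L^{A+2}\le D$.
3. Find $i<J$ with $e_{i+1}\le(1+\varepsilon)e_i$. Record $e_i$, call $F_i$ a *core*, and remove all terms of $F_{i+1}$.

Output the sum of the recorded numbers.

The index in step 3 exists. By the choice of $T_0$ we have $\mu(F_J)\le2^L\mu(F_0)$, so $e_J\le4\cdot2^Le_0$. If there were no such index, we would have $e_J>(1+\varepsilon)^Je_0\ge2^{2L}e_0$, a contradiction. Each iteration removes $T_0$, so the total time is $2^{O(L)}$.

Let $K_1,K_2,\dots$ be the cores. The removed formulas together contain every term of $F$. Each has measure at most $1+O(\varepsilon)$ times that of its core. Thus
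$$\mu(F)\le(1+O(\varepsilon))\sum_j\mu(K_j).$$

Terms $T,S$ in different cores are at distance more than $6L$. One of them therefore has more than $3L$ literals outside the other, and
$$\mu(T\wedge S)\le2^{-3L}\max\{\mu(T),\mu(S)\}\le2^{-3L}\mu(F).$$
There are at most $2^{2L}$ such pairs. By Bonferroni's inequality,
$$\sum_j\mu(K_j)\le\mu(F)+\sum_{j<j'}\mu(K_j\wedge K_{j'})\le(1+2^{-L})\mu(F).$$
The output is therefore $(1\pm O(\varepsilon))\mu(F)$. ∎

## 8. Proof of Theorem 2

Put $w=2L$ and $p=\varepsilon/(1000L^3)$. Negate the CNF to obtain a DNF, and shorten each term wider than $w$ to $w$ of its literals. The shortening can only add satisfying assignments, and it increases the measure by at most $2^{-L}$.

It therefore suffices to find an assignment that *falsifies* a DNF $F$ of width at most $w$ with $\mu(F)\le1-\varepsilon/2$.

Let $B$ be a set of variables. For an assignment $u$ to the variables outside $B$, let $F_u$ be the resulting function on $\{0,1\}^B$. Define
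$$\mathrm{err}(B)=\Pr_u[F_u\text{ depends on at least two variables}].$$
Write $F_{B\leftarrow b}$ for $F$ with all variables in $B$ set to the bit $b$. If a function depends on at most one variable, its mean is the average of its values at the all-zero and all-one inputs. Hence
$$\min_{b\in\{0,1\}}\mu(F_{B\leftarrow b})\le\mu(F)+\mathrm{err}(B).\tag{10}$$

**Lemma 9.** Let $F$ be a DNF of width at most $w$ on $n'\ge1$ variables. In time $2^{O(L)}$ one can compute a list of sets $B$ over which
$$\mathbb E\,|B|\ge pn'/2,\qquad\mathbb E\,\mathrm{err}(B)\le24p^2w^2.$$

*Proof.* For a term $T$ and a variable $v$, put
$$\phi_{T,v}(B)=\mathbf 1[v\in B]\,\bigl(2^{|T_{B\setminus\{v\}}|}-1\bigr).$$
If $B$ contains each variable independently with probability $p$, then $\mathbb E\phi_{T,v}\le p((1+p)^w-1)\le2p^2w$.

Apply Lemma 3, with error $2^{-w}p^2$, to the tests $2^{-w}\phi_{T,v}$ and $|B|/n'$. Over the resulting list, $\mathbb E|B|\ge pn'/2$, and $\mathbb E\phi_{T,v}\le3p^2w$ for all $T$ and $v$.

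For a full assignment $x$, let $T(x)$ be its first satisfied term, and let $x^v$ be $x$ with $v$ flipped. Put
$$\Psi(x,B)=\sum_{v\in\mathrm{var}(T(x))}\bigl(\phi_{T(x),v}(B)+\phi_{T(x^v),v}(B)\bigr),$$
where anything involving a nonexistent term counts as zero. For each $x$ this is a sum of at most $2w$ functions $\phi$, whose indices do not depend on $B$. So its average over the list is at most $6p^2w^2$.

It remains to show that $\mathrm{err}(B)\le4\,\mathbb E_x\Psi(x,B)$ for every $B$. Fix $u$ such that $F_u$ depends on at least two variables. Extend $u$ to $x$ by uniform bits on $B$. We show that $\mathbb E\,\Psi(x,B)\ge1/4$.

Let $T$ be the first term not falsified by $u$, and let $j=|T_B|$. Since $F_u$ is not constant, $T$ exists and $j\ge1$.

*Case $j\ge2$.* With probability $2^{-j}$, the assignment $x$ satisfies $T$. Then $T(x)=T$, and $\Psi(x,B)\ge2^{j-1}-1\ge2^j/4$.

*Case $j=1$.* Let $v$ be the variable of $T_B$, and let $b$ be the value of $v$ that falsifies $T$. Setting $v=1-b$ makes $F_u$ identically 1. Since $F_u$ depends on at least two variables, setting $v=b$ must leave it nonconstant.

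Let $S$ be the first term not falsified by $u$ together with $v=b$. It exists and has $i\ge1$ variables in $B\setminus\{v\}$. With probability $2^{-i-1}$, we have $x_v=1-b$ and $x$ satisfies $S_{B\setminus\{v\}}$. Then $T(x)=T$ and $T(x^v)=S$, so $\Psi(x,B)\ge2^i-1\ge2^{i+1}/4$. ∎

**The algorithm.** Put $\lambda=56pw^2$. Let $F$ be the current formula, with $n'\ge1$ unassigned variables. Compute the list from Lemma 9. Over this list,
$$\mathbb E[\mathrm{err}(B)+4p^2]\le28p^2w^2\le\mathbb E[\lambda|B|/n'].$$
So some $B$ in the list, necessarily nonempty, satisfies
$$\mathrm{err}(B)+4p^2\le\lambda|B|/n'.\tag{11}$$

Compute estimates $\hat\mu$, with additive error at most $p^2$, for $F$ and for all $F_{B\leftarrow b}$ with $B$ in the list. Since $1/p=L^{O(1)}$, Theorem 1 with a larger constant $A$ does this in time $2^{O(L)}$. Choose a nonempty $B$ in the list and a bit $b$ such that
$$\hat\mu(F_{B\leftarrow b})+2p^2\le\hat\mu(F)+\lambda|B|/n'.$$
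Such a pair exists by (10) and (11). Every such pair satisfies
$$\mu(F_{B\leftarrow b})\le\mu(F)+\lambda|B|/n'.$$
Replace $F$ by $F_{B\leftarrow b}$, and repeat until all variables are assigned.

There are at most $n$ iterations, so the time is $2^{O(L)}$. The sum of $|B|/n'$ over all iterations is at most $\sum_{i\le n}1/i\le2L$. The measure therefore increases by at most
$$2\lambda L=448pL^3<\varepsilon/2$$
in total. The final formula is a constant of measure less than 1, so it is 0. The assignment we have built satisfies the original CNF. ∎

## 9. Consequences

### Descriptive complexity

Recall from [AMR20] that $\Sigma\mathrm{QSO}(\mathcal L)$ builds counting functions from formulas of a logic $\mathcal L$ and natural-number constants. Its operations are binary sums and products, and sums over first- and second-order variables.

Let $\mathcal R$ consist of the finite disjunctions of formulas
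$$\exists\bar y\,\forall\bar z\ \bigwedge_j(\varphi_j\vee\ell_j).$$
Here each $\varphi_j$ is a first-order formula without second-order variables. Each $\ell_j$ is $X(\bar u)$, $\neg X(\bar u)$ or false, where $X$ is a second-order variable.

Up to equivalence, $\mathcal R$ contains the fragment $\Sigma_1[\mathrm{FO}]$ of [AMR20]. It also contains the fragment that defines the class $\#\mathrm R\Sigma_2$ of [SST95].

**Corollary 10.** Every function in $\Sigma\mathrm{QSO}(\mathcal R)$ has a deterministic approximation scheme with the time bound of Theorem 1. Here $N$ is the size of the input structure, and the constants also depend on the defining sentence.

*Proof.* Rename bound variables and distribute products over sums, as in [AMR20, §5]. The sentence becomes a fixed sum of expressions $\Sigma\bar X\,\Sigma\bar x\,\psi$, where $\psi$ is a conjunction of $\mathcal R$-formulas.

Fix the structure and the value of $\bar x$. Expand the first-order quantifiers and evaluate each $\varphi_j$. This turns $\psi$ into a DNF of polynomial size whose variables are the atoms $X(\bar a)$. The function is thus a sum of polynomially many values of #DNF. Approximate each by Theorem 1. ∎

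For $\Sigma_1[\mathrm{FO}]$ these DNFs have constant width, so earlier algorithms already apply. For $\#\mathrm R\Sigma_2$, which contains #DNF itself, the width is unbounded.

### Weighted counting

**Corollary 11.** Fix $A$. Consider a DNF of width $O(\log N)$ whose variables are independent and have arbitrary rational probabilities, where $N$ is the total input length. Its probability can be approximated within a factor $1\pm(\log N)^{-A}$ in deterministic polynomial time. In particular, this holds for the probability of any fixed Boolean union of conjunctive queries on a tuple-independent probabilistic database.

*Proof.* We may assume that $N$ is large. Eliminate the variables of probability 0 or 1, and round the other probabilities to $3N$ binary digits. This changes the probability of each assignment by a factor $1\pm2^{-N}$.

Represent each variable by a threshold test on $3N$ fresh uniform bits. By dyadic decomposition, each literal becomes a disjunction of terms with pairwise distinct widths.

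An original term with $r$ literals expands into products of these terms. Index each product by the vector $e\in\mathbb N^r$ that records how far each factor's width exceeds the least width for its literal, and put $|e|=\sum_ie_i$. The measure of the product is at most $2^{-|e|}$ times the probability of the original term.

Keep the products with $|e|\le E:=4r+4\lceil\log N\rceil$. There are at most $2^{r+E}=N^{O(1)}$ of them. The relative loss for this term is at most
$$\sum_{|e|>E}2^{-|e|}\le2^{-E/2}\Bigl(\sum_{j\ge0}2^{-j/2}\Bigr)^r\le2^{-E/2}\,4^r\le N^{-2}.$$
The whole formula therefore loses at most a $1/N$ fraction of its probability. Apply Theorem 1 to the resulting unweighted DNF.

For the last statement, a fixed union of conjunctive queries expands over the database into a DNF of constant width and polynomial size, with one variable per tuple. ∎
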